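\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Int}{\operatorname{Int}}

\title{The isotopy classes of properly embedded minimal submanifolds of hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a properly embedded submanifold of $\R^N$, of any dimension $n\ge2$ and any codimension, is isotopic to a properly embedded minimal submanifold of $\Hy^N$ if and only if it is ribbon. The examples are stable, and in codimension one they are area-minimizing. In particular, every domain of $\R^n$ embeds properly in $\Hy^{n+1}$ as an area-minimizing hypersurface, and every open $n$-manifold embeds properly and minimally in $\Hy^{2n}$.
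\end{abstract}

\section{Introduction}

Complete minimal surfaces of complicated topology are often built by induction. One adds a piece of topology near the ideal boundary, where it hardly disturbs a given compact set, and then passes to a limit. Mart\'in and Rodr\'iguez \cite{MR} did this with conjugate Jenkins--Serrin graphs, and obtained a proper minimal embedding of each non-simply connected planar domain in $\Hy^2\times\R$. They also recorded a conjecture of Ros, according to which every open orientable surface has such an embedding. Mart\'in and White \cite{MW} proved the corresponding conjecture in $\Hy^3$ by a bridge principle at infinity, and Coskunuzer \cite{Co} then proved it in $\Hy^2\times\R$. Finite topologies in $\Hy^3$ had been obtained by de Oliveira and Soret \cite{OS}, who also studied the isotopy type in some cases.

These results concern abstract surfaces in three-dimensional spaces, and two questions remain. The first is which \emph{embeddings} can be made minimal. In $\R^3$, the isotopy classification of properly embedded minimal surfaces is a theorem of Frohman and Meeks \cite{FM}. The second is what happens in higher dimension and codimension. There Anderson's solution of the asymptotic Plateau problem \cite{An} gives many examples, but it does not control their topology, and they may be singular.

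We answer both questions in hyperbolic space. The maximum principle gives one obstruction: the distance to a point has no local maximum on a minimal submanifold. We say that a properly embedded submanifold $M\subset\R^N$ is in \emph{ribbon position} if $0\notin M$ and $|x|$ restricts to a Morse function on $M$ without local maxima. We call $M$ \emph{ribbon} if it is ambient isotopic to a submanifold in ribbon position. Identifying $\Hy^N$ with $\R^N$ by normal coordinates, we show that there is no other obstruction.

\begin{quote}
{\bf Theorem.} \em Let $M\subset\R^N$ be a properly embedded submanifold of dimension $n$, with $2\le n<N$. Then $M$ is ambient isotopic to a properly embedded minimal submanifold $\Sigma\subset\Hy^N$ if and only if $M$ is ribbon. In that case $\Sigma$ can be chosen stable, and area-minimizing if $N=n+1$.
\end{quote}

No assumption of orientability, connectedness or finite topology is made. The statement is analogous to Eliashberg's characterization of Stein manifolds \cite{El}, where a bound on Morse indices also turns out to be sufficient. It has the following consequences, proved at the end of the paper.

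\begin{enumerate}[(A)]
\item Every domain of $\R^n$ is diffeomorphic to a properly embedded area-minimizing hypersurface of $\Hy^{n+1}$. This includes the Whitehead manifold in $\Hy^4$, and the uncountably many exotic $\R^4$'s of \cite{DF} in $\Hy^5$.
\item Every open (connected, non-compact) $n$-manifold embeds properly in $\Hy^{2n}$ as a stable minimal submanifold. The dimension $2n$ is optimal when $n$ is a power of $2$.
\item In codimension at least three, every properly embedded submanifold without compact components is isotopic to a stable minimal one. This fails in codimensions one and two.
\item A knot is ribbon if and only if it is isotopic to the ideal boundary of an embedded minimal disk in $\Hy^4$ which is $C^1$ and transverse at infinity.
\end{enumerate}

For $n=2$ and $N=3$, the theorem adds to the existence result of \cite{MW} a complete description of the isotopy classes that occur. Statement (D) is the hyperbolic counterpart of a theorem of Hass \cite{Ha} for the Euclidean ball; minimal disks of this kind are the objects studied by Fine \cite{Fi}.

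The proof attaches, at infinity, a handle of any index $k\le n-1$ along any framed disk. The inductive scheme comes from \cite{FMM,MR,MW}. Our two model hypersurfaces generalize the ``strip'' and the ``skillet'' of \cite{MW}, our stability condition is a scalar variant of their strict $L^\infty$ stability, and the use of dilations for star-shaped boundaries goes back to Hardt and Lin \cite{HL}. The argument of \cite{MW} relies on the regularity of area-minimizing surfaces in dimension three, which fails in our generality. Instead, we build an approximate solution in the required isotopy class, correct it by the implicit function theorem, and only afterwards show that it minimizes area. The method does not give the isotopy classification in $\Hy^2\times\R$, where vertical translations produce bounded Jacobi fields.

\section{Preliminaries}

We use the model $\Hy^N=\{(x,y): x\in\R^{N-1},\ y>0\}$, with metric $(dx^2+dy^2)/y^2$. Its compactification $\overline\Hy^N$ is a closed ball with boundary $\R^{N-1}\cup\{\infty\}$. For points and vectors in this model, the symbols $|\cdot|$ and $\dist$, dot products and unit normals $\nu$ are Euclidean. Geodesic balls, volumes, normal graphs and norms of normal fields are hyperbolic. We fix a smooth function $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

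Every orientation preserving diffeomorphism of $\R^N$ is isotopic to the identity. So two submanifolds are ambient isotopic exactly when such a diffeomorphism takes one to the other.

\subsection{Ribbon exhaustions and handles}

Let $M$ be in ribbon position. After a small isotopy, the critical values of $|x|$ on $M$ are distinct. Choose closed balls $B_0\subset B_1\subset\cdots$ centered at $0$, with boundaries transverse to $M$, such that $M\cap B_0=\emptyset$ and each shell $B_{j+1}\setminus B_j$ contains exactly one critical point. With $V_j=M\cap B_j$, we call the finite or infinite sequence $(B_j,V_j)$ a \emph{ribbon exhaustion}.

We need a precise description of the passage from one pair to the next. Let $B$ be a closed $N$-ball and $V\subset B$ a compact \emph{neat} $n$-submanifold, that is, $V$ meets $\partial B$ transversally along $\partial V$. Fix $0\le k\le n-1$ and put $m=n-k\ge1$. We use coordinates
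\[
(a,b,c,y)\in\R^k\times\R^m\times\R^{N-1-n}\times[0,\infty),\qquad z=(b,y),
\]
and we let $D=\{|a|\le1,\ z=0,\ c=0\}$.

\begin{definition}
A \emph{handle chart} for $(B,V)$ is an embedding $\Psi$ of a neighborhood of $D$ into $B$, taking $\{y=0\}$ to $\partial B$, with $\Psi^{-1}(V)=\{|a|=1,\ c=0\}$.

A \emph{profile} of width $r$ is a closed region $P$ of the $(a,z)$ half-space, bounded by a smooth neat hypersurface $Y\subset\{|a|\le1\}$, such that:
\begin{enumerate}[(i)]
\item $P$ coincides with $\{|a|\ge1\}$ on $\{|z|\ge r\}$, and contains a neighborhood of $\{z=0\}$;
\item at each point of $Y$, the outer normal satisfies $\nu\cdot a<0$ or $\nu\cdot z>0$.
\end{enumerate}
If the domain of $\Psi$ contains $\{|a|\le1,\ |z|\le r,\ c=0\}$, we write $V^\Psi$ for the result of replacing $\{|a|=1,\ c=0\}$ by $Y\times\{0\}$ in this chart.
\end{definition}

For $k=0$ the set $\{|a|\ge1\}$ is empty. A \emph{standard profile} is a set $\{|a|^2\ge g(z)\}$, where $g\le1$ is smooth, $g=1$ for $|z|\ge r$, $g(0)<0$, and $z\cdot\nabla g>0$ wherever $z\ne0$ and $g<1$.

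\begin{lemma}\label{lem:profile}
Up to an isotopy of $B$ supported near $\partial B$, the submanifold $V^\Psi$ does not depend on the profile, and depends only on the isotopy class of the germ of $\Psi$ along $D$.
\end{lemma}

\begin{proof}
Let $P$ be a profile and $P_0$ a standard profile, both of width $r$. By (ii) and a partition of unity, there is a function $\lambda>0$, equal to $1$ outside a compact set, such that $X=(-\lambda a,z)$ points strictly out of $P$ along its boundary. The same is automatically true for $P_0$.

Each orbit of $X$ with $z\ne0$ starts inside both regions and ends outside both, so it crosses each boundary exactly once. The orbits with $z=0$ cross neither. Interpolating linearly between the two crossing times gives an isotopy of neat hypersurfaces which is constant outside $\{|a|\le1,\ |z|\le r\}$. The isotopy extension theorem gives the first assertion. For the second, use one sufficiently thin profile for all the charts of the isotopy.
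\end{proof}

The next lemma is standard embedded Morse theory, in the form that we need.

\begin{lemma}\label{lem:morse}
Let $(B,V)$, $(B^+,V^+)$ be consecutive terms of a ribbon exhaustion, and let $K\subset\Int B$ be compact. There are a handle chart $\Psi$ for $(B,V)$, with image disjoint from $K$, and a diffeomorphism $(B,V^\Psi)\to(B^+,V^+)$ which is the identity on $K$.
\end{lemma}

\begin{proof}
Let $p$ be the critical point, $t_0=|p|$, and $k\le n-1$ its index. Radial projection to the unit sphere is an immersion of $M$ near $p$. By the Morse lemma, there are coordinates $(a,b,c)$ on the sphere in which $M$ is given near $p$ by $c=0$, $|x|=t_0-|a|^2+|b|^2$.

Take $\eta>0$ small. For $|\tau|\le\eta$, identify the ball of radius $t_0+\tau$ with the ball of radius $t_0$, by radial diffeomorphisms which fix $B$ and turn $y=t_0+\tau-|x|$ into a fixed collar coordinate. Then $M$ becomes a set $V_\tau$, given near the origin of coordinates by $c=0$, $|a|^2=|b|^2+y-\tau$. Away from the origin, $V_\tau$ is a smooth family of neat submanifolds.

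Let $\chi_0(z)\geq 0$ be a radially non-increasing cutoff with small support and $\chi_0(0)=1$. Replace the last equation by
\[
|a|^2-|b|^2-y+\tau+(\eta-\tau)\chi_0(z)=0.
\]
The left side equals $\eta$ at the origin, and elsewhere its derivative along $(-a,z)$ is negative. So we obtain an isotopy of neat submanifolds. At $\tau=\eta$ it is $V_\eta$. At $\tau=-\eta$ it is $V_{-\eta}^\Psi$, for the chart and the standard profile
\[
\Psi(a,b,c,y)=\big(a\sqrt{|b|^2+y+\eta},\,b,c,y\big),\qquad g=1-\frac{2\eta\chi_0}{|b|^2+y+\eta}.
\]
As there are no other critical points, the pairs given by $V_{-\eta}$ and $V_\eta$ are diffeomorphic to $(B,V)$ and $(B^+,V^+)$ by maps which fix $K$.
\end{proof}

\begin{lemma}\label{lem:adapted}
Let $B=\overline\Hy^N$, and suppose that $V$ coincides near $\partial B$ with $\Gamma\times[0,y_0)$, where $\Gamma\subset\R^{N-1}$ is compact. Then the germ of any handle chart is isotopic to a product $\Psi(a,b,c,y)=(\psi(a,b,c),y)$ such that:
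\begin{enumerate}[(1)]
\item along $\partial D$, the radial derivative $\partial\psi/\partial|a|$ is a unit vector orthogonal to $\Gamma$;
\item along $D$, the vectors $\partial\psi/\partial b_i$, $\partial\psi/\partial c_j$ are orthonormal and orthogonal to $\psi(D)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $k<N-1$, we may assume that $\Psi(D)$ misses $\infty$. Write $\Psi=(\Psi_1,\Psi_2)$ and $u=(a,b,c)$. The charts $(\Psi_1(u,\tau y),\Psi_2(u,\tau y)/\tau)$ deform $\Psi$, as $\tau\to0$, to a chart $(\psi(u),\lambda(u)y)$ with $\lambda>0$. We then deform $\lambda$ to $1$.

Let $\Gamma_0=\{|a|=1,\ c=0\}$, and give the $u$-space the metric induced by $\psi$. Along $\partial D$, deform the radial vector linearly to its normalized component orthogonal to $\Gamma_0$, keeping $T\Gamma_0$ fixed. This path of linear maps is induced by the flow of a time-dependent vector field which vanishes on $\Gamma_0$ and has prescribed first derivatives along $\partial D$. Precomposing with this flow gives (1).

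Next apply the Gram--Schmidt deformation to $(TD,\partial_b,\partial_c)$ along $D$, keeping $TD$ fixed. By (1) it preserves $T\Gamma_0$ along $\partial D$. It is therefore induced by a vector field which vanishes on $D$ and is tangent to $\Gamma_0$. This gives (2) and preserves (1).
\end{proof}

\subsection{Minimizing sets}

A set $F\subset\Hy^{n+1}$ is \emph{minimizing} if it minimizes perimeter under compactly supported changes. We always take the open representative whose boundary is the support of its perimeter. The complement of $\overline F$ is then also minimizing. We use the following facts; see \cite{Gi,Si1} for the first three.

\begin{enumerate}[(M1)]
\item Every sequence of minimizing sets subconverges in $L^1_{loc}$ to a minimizing set.
\item If $q\in\overline F$, then $F$ fills at least a fixed fraction of each geodesic ball of radius at most $1$ centered at $q$. In particular, if $F_i\to F$, limits of points of $\overline{F_i}$ lie in $\overline F$, and likewise for the complements.
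\item If $F_i\to F$ and $\partial F$ is smooth, then $\partial F_i\to\partial F$ smoothly, with multiplicity one, on compact sets.
\item The support of a stationary $n$-varifold cannot touch a strictly mean convex hypersurface from the mean convex side. If it touches a connected smooth minimal hypersurface and lies on one side of it, then it contains it \cite{SW}.
\item If $F\subset F'$ are minimizing, then $\partial F\cap\partial F'$ is a union of components of $\partial F$ \cite{Si2}.
\end{enumerate}

A \emph{half-ball} is the upper half of an open Euclidean ball centered on $\{y=0\}$; its \emph{base} is the corresponding closed ball of $\R^n$. Let $T$ be a properly embedded minimal hypersurface, or a union of components of a minimizing boundary. Growing concentric half-balls and applying (M4), we obtain:

\begin{enumerate}[(M1)]\setcounter{enumi}{5}
\item If the Euclidean closure of $T$ misses the base of a half-ball, then $T$ misses the half-ball. In particular, if $T\neq\emptyset$, its closure meets $\R^n$.
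\end{enumerate}

\begin{definition}
Let $\Omega\subset\R^n$ be open and $\Omega^e=\R^n\setminus\overline\Omega$. A set $F$ \emph{spans} $\Omega$ if it contains every half-ball with base in $\Omega$ and misses every half-ball with base in $\Omega^e$. We denote by $\cM(\Omega)$ the family of minimizing sets that span $\Omega$.
\end{definition}

This family is never empty (compare \cite{An}). Indeed, minimize perimeter among the sets which agree, outside a large geodesic ball, with the union of the half-balls based in $\Omega$. Since hyperplanes are uniquely minimizing, the minimizer spans $\Omega$. Now let the ball grow and use (M1). If $\Omega$ is $\emptyset$, $\R^n$ or a half-space, then clearly $\cM(\Omega)=\{\Omega\times(0,\infty)\}$.

The following lemma says that thin pieces of the boundary data disappear in the limit.

\begin{lemma}\label{lem:limit}
Let $F_i$ span $\Omega_i$, and suppose that $F_i$ converges in $L^1_{loc}$ to a minimizing set $F$. Let $\Omega$ be open, and let $Z$ be a smooth submanifold of dimension less than $n$, closed in $\R^n\setminus\partial\Omega$. Assume that each compact subset of $\Omega\setminus Z$ (resp. $\Omega^e\setminus Z$) lies in $\Omega_i$ (resp. $\Omega_i^e$) for large $i$. Then $F\in\cM(\Omega)$.
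\end{lemma}

\begin{proof}
The set $F$ misses the half-balls based in $\Omega^e\setminus Z$. Let $p\in\Omega^e\cap Z$. Using balls of a fixed small radius tangent to $Z$, we see that $F\subset\{\dist(x,Z)\le Cy^2\}$ near $(p,0)$. A unit geodesic ball centered at height $y$ near $(p,0)$ meets this region in volume $O(y)$. By (M2), $F$ misses a neighborhood of $(p,0)$.

Hence the closure of $F$ misses $\Omega^e$. By (M6), $F$ misses every half-ball based in $\Omega^e$. The same argument applies to the complement of $F$.
\end{proof}

In this situation we say that $\Omega_i$ \emph{converges to $\Omega$ up to the slit $Z$}. To \emph{rescale at} a point $(x_0,y_0)$ means to apply the isometry $q\mapsto(q-(x_0,0))/y_0$.

\subsection{Strongly stable submanifolds}

On an $n$-submanifold of $\Hy^N$ with second fundamental form $A$, let
\[
\cL=\Delta+|A|^2-n .
\]
A \emph{subsolution} is a bounded function $u\ge0$ in $W^{1,2}_{loc}$ with $\cL u\ge0$ weakly. We call a properly embedded minimal submanifold \emph{strongly stable} if its only subsolution is $0$.

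The Jacobi operator on normal fields is $J=\Delta^\perp+\tilde A-n$, where $\tilde A\xi=\sum\langle A_{ij},\xi\rangle A_{ij}$. Since $\tilde A\le|A|^2$, Kato's inequality gives
\begin{equation}\label{eq:kato}
\cL|\xi|\ge-|J\xi|\quad\text{weakly}.
\end{equation}
Strong stability implies stability. Indeed, a destabilizing field $\xi$ would make $\int|\nabla|\xi||^2+(n-|A|^2)|\xi|^2$ negative. The first Dirichlet eigenfunction of $\cL$ on a large compact domain, extended by zero, would then be a subsolution.

A totally geodesic $\Hy^n$ is strongly stable. If $d$ is the distance to one of its points, then $\cL\cosh d=0$, so every subsolution is bounded by $\varepsilon\cosh d$ for all $\varepsilon>0$.

We write $(\Sigma_i,q_i)\to\Lambda$ if there are isometries of $\Hy^N$, taking $q_i\in\Sigma_i$ to a fixed point, under which $\Sigma_i$ converges to an isometric copy of $\Lambda$, smoothly and with multiplicity one on compact subsets of $\Hy^N$. A sequence of properly embedded submanifolds $\Sigma_i$ is \emph{modelled on} a family $\mathcal F$ if every pointed subsequence has a further subsequence converging to a member of $\mathcal F$.

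\begin{lemma}\label{lem:sub}
Let $(\Sigma_i,q_i)\to\Lambda$, with $\Lambda$ minimal. Suppose that $u_i\in W^{1,2}_{loc}(\Sigma_i)$ satisfy $0\le u_i\le1$ and $\cL u_i\ge-\eta_i$, with constants $\eta_i\to0$. If the essential supremum of $u_i$ on the unit ball about $q_i$ is at least $1/2$, then $\Lambda$ is not strongly stable.
\end{lemma}

\begin{proof}
By Caccioppoli's inequality, a subsequence converges, weakly in $W^{1,2}_{loc}$ and strongly in $L^2_{loc}$, to a subsolution on $\Lambda$. By the local maximum estimate \cite[Theorem 8.17]{GT}, the limit is not zero.
\end{proof}

\begin{proposition}\label{prop:correct}
Let $\Sigma_i$ be modelled on a family of strongly stable minimal submanifolds. For large $i$ there is a normal field $\xi_i$ on $\Sigma_i$ whose graph $\Sigma_i'$ is a properly embedded, strongly stable minimal submanifold. The fields $\xi_i$ and each of their derivatives tend uniformly to zero. Moreover, there is $\delta>0$ such that, for large $i$, $\xi_i$ is the only field with minimal graph and $C^{2,\alpha}$ norm less than $\delta$.
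\end{proposition}

\begin{proof}
Taking pointed limits, we see that for large $i$ the $\Sigma_i$ have tubular neighborhoods of uniform radius and uniform bounds on each derivative of $A$. Their mean curvature vectors $H_i$ tend uniformly to zero, together with each derivative.

By \eqref{eq:kato} and Lemma \ref{lem:sub}, there is $C$ such that, for large $i$,
\[
\sup|\xi|\le C\sup|J\xi| .
\]
This holds for bounded fields on $\Sigma_i$. It also holds for fields on a smooth compact domain which vanish on its boundary, because $|\xi|$ may be extended by zero. So the Dirichlet problem for $J$ is solvable on compact domains. By exhaustion and Schauder estimates, $J:C^{2,\alpha}\to C^{0,\alpha}$ is invertible, with uniformly bounded inverse.

Transport the mean curvature vector of the graph of $\xi$ back along the normal geodesics, and project it to the normal bundle of $\Sigma_i$. For small $\xi$, the result vanishes exactly when the graph is minimal. It has the form $H_i+J\xi+Q_i(\xi)$, where $Q_i(0)=0$ and
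\[
\|Q_i(\xi)-Q_i(\xi')\|_{0,\alpha}\le C\big(\|\xi\|_{2,\alpha}+\|\xi'\|_{2,\alpha}\big)\|\xi-\xi'\|_{2,\alpha}.
\]
The contraction principle gives existence, uniqueness and $\|\xi_i\|_{2,\alpha}\le C\|H_i\|_{0,\alpha}$. Elliptic regularity controls the higher derivatives. Finally, $\Sigma_i'$ is modelled on the same family as $\Sigma_i$, so it is strongly stable for large $i$ by Lemma \ref{lem:sub}.
\end{proof}

\subsection{The two models}

Fix $k$ and $m=n-k\ge1$ as before. Write the points of $\Hy^{n+1}$ as $(s,w,b,y)$, with $(s,w)\in\R\times\R^{k-1}$ and $b\in\R^m$, and put $z=(b,y)$. We consider two domains of $\R^n$.
\begin{itemize}
\item The cylinder $\Omega_\cC=\{|b|<1\}$. In this case $\cT$ is the group of translations in $(s,w)$, and $W=\Omega_\cC$.
\item The domain $\Omega_\cS$ obtained by rounding the corner of $\{s<0\}\cup\{|b|<1\}$. In the $(s,|b|)$-plane, its boundary is a smooth curve made of the half-lines $\{s=0,\ |b|\ge2\}$ and $\{s\ge1,\ |b|=1\}$, joined by a convex arc in $[0,1]\times[1,2]$. In this case $\cT$ is the group of translations in $w$, and $W=\{s<0,\ |b|<1\}$.
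\end{itemize}
If $k=0$, the variables $s,w$ are absent and only the ball $\Omega_\cC$ is used. Each domain is strictly star-shaped with respect to every point of $W$. We say that one hypersurface is \emph{asymptotic} to another along an end if there it is the normal graph of a function tending uniformly to zero with all derivatives.

\begin{proposition}\label{prop:models}
For $\Omega=\Omega_\cC$ or $\Omega_\cS$, the family $\cM(\Omega)$ has exactly one element. Its boundary, called $\cC$ or $\cS$, is a smooth $\cT$-invariant hypersurface with the following properties.
\begin{enumerate}[(1)]
\item The outer normal satisfies $\nu\cdot(q-(p,0))>0$ at each point $q$, for every $p\in W$.
\item It is asymptotic to $\partial\Omega\times(0,\infty)$ as $y\to0$. On $\cC$, $|z|$ is bounded. The hypersurface $\cS$ lies in $\{s\ge0\}$. It is asymptotic to $\{s=0\}$ as $|z|\to\infty$, with $s\to0$, and to $\cC$ as $s\to\infty$.
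\item It is strongly stable.
\end{enumerate}
\end{proposition}

\begin{proof}
We run the whole argument first for $\Omega_\cC$ and then for $\Omega_\cS$. The family $\cM(\Omega)$ is compact and $\cT$-invariant. Its elements contain $\{|z|<1\}$, and in the second case also $\{s<0\}$.

\medskip\noindent\emph{Step 1: estimates, uniform in $E\in\cM(\Omega)$.}
The boundary $\partial\Omega$ has interior and exterior tangent balls of a fixed radius $r_0$. Therefore
\begin{equation}\label{eq:near}
(x,y)\in E\iff x\in\Omega,\qquad\text{whenever } y<r_0\text{ and }\dist(x,\partial\Omega)>y^2/r_0 .
\end{equation}

Take $E_i\in\cM(\Omega)$ and $q_i\in\overline{E_i}$ with $|z_i|\to\infty$, and rescale at $q_i$. The region $\{|b|<2\}$ either disappears or shrinks to a $k$-plane. For $\Omega_\cC$, the domains converge to $\emptyset$ up to a slit. Lemma \ref{lem:limit} then contradicts (M2). Thus $|z|$ is bounded on all elements of $\cM(\Omega_\cC)$. For $\Omega_\cS$, a subsequence of the domains converges up to a slit to $\{s<-\lim s_i/y_i\}$, and (M2) gives $\lim s_i/y_i\le0$. Thus
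\begin{equation}\label{eq:sublinear}
s\le o(1)\,y\quad\text{on }\overline E\text{ as }|z|\to\infty .
\end{equation}

We improve this to a decay estimate. The region below a graph $s=U(z)$ is strictly mean convex if
\[
Q(U):=(1+|\nabla U|^2)\Big(\Delta U-\frac nyU_y\Big)-\nabla^2U(\nabla U,\nabla U)<0,
\]
with Euclidean derivatives. Put $r=|z|$ and $v=r^{-\theta}(1+y/r)$. A direct computation gives
\[
\Delta v-\frac nyv_y=r^{-\theta-2}\Big(\theta(\theta+k+1)+(\theta+1)(\theta+k)\frac yr-n\frac ry\Big).
\]
Since $k\le n-1$ and $y\le r$, this is at most $-\frac12r^{-\theta-2}$ for a small fixed $\theta>0$.

Given $\eta>0$, use \eqref{eq:sublinear} to choose $r_1$ with $s\le\eta y$ on $\overline E\cap\{r\ge r_1\}$. For $0<\mu\le\eta$, let $U=\eta r_1^{1+\theta}v+\mu y$. On $\{r\ge r_1\}$ we have $|\nabla U|\le C\eta$ and $|\nabla^2U|\le C\eta r_1^{1+\theta}r^{-\theta-2}$. So $Q(U)<0$ there, once $\eta$ is fixed small enough.

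Suppose that the supremum of $s-U$, over all $E\in\cM(\Omega_\cS)$ and all points of $\overline E\cap\{r\ge r_1\}$, is positive. Along a maximizing sequence, $r$ is bounded by \eqref{eq:sublinear}. Also $s$ is bounded and $y$ is bounded below, because $s\le\eta y$. After translating in $w$, the supremum is attained by some $E$. It is attained at a point with $r>r_1$, since $U\ge\eta r_1\ge s$ when $r=r_1$. This contradicts (M4). Letting $\mu\to0$, we obtain
\begin{equation}\label{eq:decay}
s\le C|z|^{-\theta}\quad\text{on }\overline E\cap\{|z|\ge r_1\}.
\end{equation}

\medskip\noindent\emph{Step 2: sliding.}
Fix $p\in W$, and let $\delta_\lambda$ be the dilation of factor $\lambda>1$ centered at $(p,0)$. It is an isometry. We claim that the set
\[
K_\lambda=\bigcup_{E,E'\in\cM(\Omega)}\big(\overline E\setminus\delta_\lambda E'\big)
\]
is empty for all $\lambda>1$. This holds for large $\lambda$. Indeed, Step 1 gives $\overline E\subset\{|z|\le C\}$ in the first case and $\overline E\subset\{|z|\le C\}\cup\{s\le C\}$ in the second, and $\delta_\lambda E'$ contains these sets.

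Next, for $\lambda$ in a compact subset of $(1,\infty)$, the sets $K_\lambda$ lie in a subset of $\Hy^{n+1}$ which is compact modulo $\cT$. To see this, note first that $\delta_\lambda\Omega$ contains a uniform neighborhood of $\Omega$, because $\Omega$ is star-shaped with respect to a ball around $p$. So $y$ is bounded below on $K_\lambda$, by \eqref{eq:near}. For $\Omega_\cC$ this suffices.

For $\Omega_\cS$, the set $\delta_\lambda E'$ contains $\{s<(\lambda-1)|s(p)|\}$. By \eqref{eq:decay}, $|z|$ is bounded on $K_\lambda$, and $s$ is bounded below. If $s$ were not bounded above, we could translate in $(s,w)$ and pass to the limit. The translates of $E$ and $E'$ converge to elements of $\cM(\Omega_\cC)$, so we would contradict the claim for $\Omega_\cC$.

If the claim fails, there is therefore a largest $\lambda$ with $K_\lambda\ne\emptyset$. For this value there are $E,E'$ such that $E\subset\delta_\lambda E'$ and the two boundaries meet. By (M5), their intersection is a union of components of $\partial E$. It lies in $K_\lambda$, where $y$ is bounded below. This contradicts (M6).

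\medskip\noindent\emph{Step 3: uniqueness, regularity and asymptotics.}
Letting $\lambda\to1$ gives $E\subset E'$ for all $E,E'\in\cM(\Omega)$. So $E$ is unique, and hence $\cT$-invariant.

Step 2 also shows that $E$ contains the open segment from any $q\in\overline E$ to any point of $W\times\{0\}$. The directions of these segments form an open cone. Thus $\partial E$ is locally a Lipschitz graph, and a Lipschitz minimal graph is smooth. Moreover $\nu\cdot(q-(p,0))\ge0$ for all $p\in W$. Equality at one point of the open set $W$ would force $\nu=\pm\partial_y$, and then the product would be $\pm y\ne0$. This proves (1).

For (2), take a sequence of points going out one of the listed ends, on either of the two hypersurfaces being compared, and rescale at these points. By Step 1 and Lemma \ref{lem:limit}, both sides converge to the unique minimizing set spanning the same half-space or cylinder. By (M3) the convergence is smooth, which gives (2).

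\medskip\noindent\emph{Step 4: strong stability.}
Let $\Lambda$ be $\cC$ or $\cS$. By (2), along sequences which diverge modulo $\cT$, the pointed limits of $\Lambda$ are $\Hy^n$ or, if $\Lambda=\cS$, also $\cC$. These are already known to be strongly stable. By Lemma \ref{lem:sub}, there is a set $K\subset\Lambda$, the closure of an open set and compact modulo $\cT$, such that every subsolution vanishing on $K$ is zero.

The dilations centered at $p\in W$ give the positive $\cT$-invariant solution $\phi=\nu\cdot(q-(p,0))/y$ of $\cL\phi=0$. Each component of $\Lambda$ accumulates at a point of $\partial\Omega$, by (M6). There $\phi\to\infty$, by (2) and strict star-shapedness.

Let $u$ be a subsolution and $\tau=\operatorname{ess\,sup}_Ku/\phi$. Then $(u-\tau\phi)_+$ is a subsolution vanishing on $K$, so $u\le\tau\phi$ everywhere. The non-negative supersolution $\tau\phi-u$ has essential infimum zero on $K$. By the weak Harnack inequality \cite[Theorem 8.18]{GT}, suitable $\cT$-translates of it converge to zero in $L^1_{loc}$ on some component of $\Lambda$. Hence $\tau\phi\le\sup u$ on that component. Since $\phi$ is unbounded there, $\tau=0$ and $u=0$.
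\end{proof}

We now cut off the ends of the models, using a large parameter $R$. Multiply the function which represents $\cS$ over $\{s=0\}$ by $\chi(|z|/R)$. Multiply the one which represents it over $\cC$ by $\chi(s/R)$. Finally, multiply the function which represents the result over $\partial\Omega_\cS\times(0,\infty)$ by $1-\chi(Ry)$. We call the resulting hypersurface $\cS_R$. Applying only the last operation to $\cC$ defines $\cC_R$.

\begin{lemma}\label{lem:cut}
As $R\to\infty$, $\cC_R$ is modelled on $\{\cC,\Hy^n\}$ and $\cS_R$ is modelled on $\{\cS,\cC,\Hy^n\}$. For large $R$:
\begin{enumerate}[(1)]
\item both are $\cT$-invariant, coincide with $\partial\Omega\times(0,\infty)$ near $y=0$, and enclose $\{|z|\le1/2\}$;
\item $\cS_R$ lies in $\{s\ge0\}$, and coincides with $\{s=0\}$ for $|z|\ge3R$ and with $\cC_R$ for $s\ge3R$;
\item $\nu\cdot z>0$ on $\cC_R$, and at each point of $\cS_R$ either $\nu\cdot\partial_s>0$ or $\nu\cdot z>0$.
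\end{enumerate}
\end{lemma}

\begin{proof}
The hyperbolic derivatives of the three cutoffs are bounded independently of $R$. So $\cC_R$ and $\cS_R$ are normal graphs over $\cC$ and $\cS$ of functions tending uniformly to zero with all derivatives. This gives the first assertion. Items (1) and (2) follow from the construction; note that $\{s\ge0\}$ is geodesically convex.

For (3) it suffices to bound $\max\{\nu\cdot\partial_s,\ \nu\cdot z/|z|\}$ below by a positive constant on $\cS$, and $\nu\cdot z/|z|$ on $\cC$. On sets which are compact modulo $\cT$, use Proposition \ref{prop:models}(1), with $p=(-1,0,0)$ for $\cS$ and $p=0$ for $\cC$. Along the ends, use Proposition \ref{prop:models}(2).
\end{proof}

\section{Main Theorem}

We first describe the class of submanifolds in which the induction takes place. A properly embedded $\Sigma\subset\Hy^N$ is \emph{regular at infinity} if there is a compact smooth $(n-1)$-submanifold $\Gamma\subset\R^{N-1}$ with the following property. Outside a compact set, $\Sigma$ is the normal graph over $\Gamma\times(0,y_0)$ of a field $\xi$ which tends to zero with all derivatives as $y\to0$. Then $\Sigma\cup\Gamma$ is a compact $C^1$ submanifold of $\overline\Hy^N$, orthogonal to the boundary.

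For small $\sigma>0$, let $\Sigma^\sigma$ be obtained by replacing $\xi$ with $(1-\chi(y/\sigma))\xi$. It is vertical on $\{y\le\sigma/2\}$, so its closure $\overline{\Sigma^\sigma}$ is smooth and neat. Translate each normal fiber of $\Gamma\times(0,y_0)$ by $-\chi(y/\sigma)\xi$, with a fixed cutoff in the unit ball of the fiber. This defines a diffeomorphism $\Phi_\sigma$ of $\Hy^N$, supported in $\{y\le6\sigma\}$, which takes $\Sigma$ to $\Sigma^\sigma$. The maps $\Phi_\sigma\circ\Phi_{\sigma'}^{-1}$ have compact support.

\begin{definition}
Let $(B,V)$ be a term of a ribbon exhaustion. We say that $(\Sigma,G)$ is an \emph{admissible pair} for $(B,V)$ if:
\begin{enumerate}[(i)]
\item $\Sigma$ is minimal, strongly stable and regular at infinity, with boundary $\Gamma$;
\item when $N=n+1$, $\Sigma$ bounds the only element of $\cM(\Omega)$, where $\Omega\subset\R^n$ is either of the two sides of $\Gamma$;
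\item $G:\Hy^N\to\Int B$ is an orientation preserving diffeomorphism, and for small $\sigma$ the map $G\circ\Phi_\sigma^{-1}$ extends to a diffeomorphism $(\overline\Hy^N,\overline{\Sigma^\sigma})\to(B,V)$.
\end{enumerate}
\end{definition}

In (ii), the sides of $\Gamma$ are the two classes in the alternating coloring of $\R^n\setminus\Gamma$. Condition (iii) does not depend on $\sigma$, and it implies $G(\Sigma)=V\cap\Int B$.

The central step of the construction is the following lemma, which attaches one handle while keeping control on a compact set.

\begin{lemma}\label{lem:main}
Let $(B,V)$, $(B^+,V^+)$ be consecutive terms of a ribbon exhaustion, and let $(\Sigma,G)$ be admissible for $(B,V)$. Given a compact set $K\subset\Hy^N$, $j\in\mathbb N$ and $\varepsilon>0$, there is a pair $(\Sigma^+,G^+)$, admissible for $(B^+,V^+)$, with $\|G^+-G\|_{C^j(K)}<\varepsilon$.
\end{lemma}

\begin{proof}
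Let $K_1$ be a compact neighborhood of $K$, and fix $\sigma_0$ so small that $K_1\subset\{y>6\sigma_0\}$. Apply Lemma \ref{lem:morse} to $G(K_1)$, and pull the chart back by $G\circ\Phi_{\sigma_0}^{-1}$. By Lemmas \ref{lem:profile} and \ref{lem:adapted}, we may replace it by a product chart $\Psi=\psi\times\mathrm{id}$ as in Lemma \ref{lem:adapted}. We obtain a diffeomorphism
\[
\big(\overline\Hy^N,(\overline{\Sigma^{\sigma_0}})^\Psi\big)\to(B^+,V^+)
\]
which equals $G$ on $K_1$. The chart $\Psi$ stays fixed from now on, and $k$ denotes its index.

Let $R$ be large and $t=R^{-3}$. If $k\ge1$, we define $Y_R$ as the closure of
\[
\Big\{(a,z):\ \Big(\frac{1-|a|}t,\ 0,\ \frac zt\Big)\in\cS_R\Big\}.
\]
Near $a=0$ this is the cylinder $t\,\cC_R$, so it is smooth. If $k=0$, we let $Y_R$ be the closure of $t\,\cC_R$. By Lemma \ref{lem:cut}, $Y_R$ bounds a profile of width $3R^{-2}$.

All the $\Sigma^\sigma$ with $1/R\le\sigma\le\sigma_0$ are vertical on $\{y\le1/(2R)\}$, and this region contains the handle. Let $\Sigma_R$ be the result of attaching the handle to $\Sigma^{1/R}$ with this profile. Then $\Sigma_R=\Sigma$ on $K_1$, and near $y=0$ it is a vertical cylinder over a compact smooth submanifold $\Gamma_R$. Varying $\sigma$ and using Lemma \ref{lem:profile}, we obtain a diffeomorphism
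\[
G_R:(\overline\Hy^N,\overline{\Sigma_R})\to(B^+,V^+),\qquad G_R=G\ \text{ on }K_1 .
\]

\begin{claim}\label{cl:model}
As $R\to\infty$, $\Sigma_R$ is modelled on $\{\Sigma,\cS,\cC,\Hy^n\}$, where $\cS,\cC\subset\Hy^{n+1}\subset\Hy^N$.
\end{claim}

Let $q_R\in\Sigma_R$. Suppose first that the hyperbolic distance from $q_R$ to $\Psi(\{|a|\le1,\ c=0,\ |z|\le3R^{-2}\})$ tends to infinity. Then the pointed limits are those of $\Sigma^{1/R}$. This is a normal graph over $\Sigma$ of a field tending uniformly to zero with all derivatives, so the limits are $\Sigma$ or $\Hy^n$.

Otherwise, along a subsequence, $y(q_R)=O(R^{-2})$ and $q_R$ converges to a point $\psi(a_0,0,0)$ of $\psi(D)$. On geodesic balls of fixed radius about $q_R$, the submanifold $\Sigma_R$ is $\Psi(Y_R\times\{0\})$. Rescale the source and the target at the points corresponding to $q_R$. Then $\Psi$ converges smoothly to its differential at $(a_0,0,0,0)$.

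If $|a_0|<1$, the relevant part of $Y_R$ is $t\,\cC_R$. It is invariant under affine changes of the variable $a$. By Lemma \ref{lem:adapted}(2), the differential is an isometry after such a change.

If $|a_0|=1$, use the coordinate $s=1-|a|$ together with local coordinates $w$ on the unit sphere. In these coordinates $Y_R$ is $t\,\cS_R$, whatever the choice of $w$. By Lemma \ref{lem:adapted}, we can choose $w$ so that the differential is an isometry.

In both cases the pointed limits are those of $\cC_R$ or $\cS_R$, and Lemma \ref{lem:cut} proves the claim.

\medskip
All the models are strongly stable, since $\cL$ does not change under the inclusion $\Hy^{n+1}\subset\Hy^N$. For large $R$, Proposition \ref{prop:correct} gives a strongly stable minimal graph $\Sigma_R'$ of a small field $\xi_R$ over $\Sigma_R$.

\begin{claim}
For large $R$, $\Sigma_R'$ is regular at infinity, with boundary $\Gamma_R$.
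\end{claim}

Fix $R$ and rescale at points of $\Sigma_R$ with $y\to0$. Then $\Sigma_R$ converges to $\Hy^n$, and $\xi_R$ subconverges smoothly to a small field on $\Hy^n$ with minimal graph. The uniqueness in Proposition \ref{prop:correct}, applied to the constant sequence $\Hy^n$, shows that this field is zero. So $\xi_R$ tends to zero with all derivatives as $y\to0$, which is the claim.

\begin{claim}
If $N=n+1$ and $R$ is large, then $\Sigma_R'$ satisfies condition (ii).
\end{claim}

Let $\Omega$ be the side of $\Gamma$ which corresponds to $\{|a|>1\}$ in the chart. Let $\Omega_R\supset\Omega$ be the side of $\Gamma_R$ obtained by adding the handle. By (M6), one side $F_R'$ of $\Sigma_R'$ spans $\Omega_R$. Take any $F_R\in\cM(\Omega_R)$. We must show that $F_R=F_R'$ for large $R$.

Choose arbitrary points $q_R=(x_R,y_R)\in\Hy^{n+1}$, rescale at $q_R$, and pass to a subsequence. By (M1), the sets $F_R$ converge to a minimizing set $F$. By Claim \ref{cl:model}, the sets $F_R'$ converge to a set $F'$ whose boundary is empty or is a copy of $\Sigma$, $\cS$, $\cC$ or $\Hy^n$. So $F'$ is also minimizing, and its boundary is smooth.

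The set $\Omega_R\setminus\Omega$ lies within distance $O(t)$ of $\psi(D)$. Near $\psi(D)$, the domain $\Omega_R$ is described in the chart by $t\,\Omega_\cS$ or $t\,\Omega_\cC$. Hence the rescaled domains converge, up to a slit, to a domain $\Omega_\infty$ as follows.
\begin{itemize}
\item If $q_R$ converges in $\Hy^{n+1}$, then $\Omega_\infty$ is similar to $\Omega$, and the slit comes from $\psi(D\setminus\partial D)$.
\item If $|q_R|\to\infty$, then $\Omega_\infty$ is $\emptyset$ or $\R^n$, and the slit is at most a point.
\item If $y_R\to0$ and $y_R/t\to\infty$, then $\Omega_\infty$ is $\emptyset$, $\R^n$ or a half-space, and the slit lies in a $k$-plane.
\item If $y_R/t$ is bounded, there is no slit. By Lemma \ref{lem:adapted}, $\Omega_\infty$ is $\emptyset$, $\R^n$, a half-space, or is similar to $\Omega_\cS$ or $\Omega_\cC$.
\end{itemize}
In every case $\cM(\Omega_\infty)$ has a single element, by condition (ii) for $\Sigma$ and Proposition \ref{prop:models}. Lemma \ref{lem:limit} then gives $F=F'$. By (M3), $\partial F_R$ and $\Sigma_R$ converge smoothly to the same limit.

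Since the points $q_R$ were arbitrary, $\partial F_R$ is a normal graph over $\Sigma_R$ whose $C^{2,\alpha}$ norm tends to zero. By the uniqueness in Proposition \ref{prop:correct}, $\partial F_R=\Sigma_R'$ for large $R$. Both sets span $\Omega_R$, so $F_R=F_R'$. This proves the claim.

\medskip
It remains to define $G^+$. For $\sigma$ small enough, depending on $R$, the submanifold $(\Sigma_R')^\sigma$ is the graph over $\Sigma_R$ of the compactly supported field $(1-\chi(y/\sigma))\xi_R$. Translating the normal fibers, with a fixed cutoff, gives a compactly supported diffeomorphism $\Theta_R$ which takes $\Sigma_R$ to $(\Sigma_R')^\sigma$. As $R\to\infty$, $\Theta_R$ tends smoothly to the identity on $K_1$. For large $R$ we take
\[
\Sigma^+=\Sigma_R',\qquad G^+=G_R\circ\Theta_R^{-1}\circ\Phi_\sigma',
\]
where $\Phi'_\sigma$ is the diffeomorphism associated with $\Sigma_R'$. This pair is admissible for $(B^+,V^+)$, and $G^+\to G$ smoothly on $K$ as $R\to\infty$.
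\end{proof}

We can now iterate.

\begin{theorem}\label{th:main}
Let $M\subset\R^N$ be a properly embedded $n$-submanifold, with $2\le n<N$. Then $M$ is ambient isotopic to a properly embedded minimal submanifold $\Sigma\subset\Hy^N$ if and only if $M$ is ribbon. In that case $\Sigma$ can be chosen so that:
\begin{enumerate}[(1)]
\item $\Sigma$ is stable;
\item if $N=n+1$, then $\Sigma$ is the boundary of a minimizing set;
\item if $M$ is in ribbon position with finitely many critical points, then $\Sigma$ is regular at infinity, and its ideal boundary is isotopic to the intersection of $M$ with a large sphere.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\Sigma$ be properly embedded and minimal. By Sard's theorem for the normal exponential map, the distance $d$ to a generic point $p\notin\Sigma$ is a Morse function on $\Sigma$. Since $\Delta_\Sigma\cosh d=n\cosh d>0$, it has no local maxima. So $\Sigma$ is in ribbon position in normal coordinates centered at $p$.

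Conversely, let $(B_j,V_j)$ be a ribbon exhaustion of $M$. We start with $\Sigma_0=\emptyset$ and an orientation preserving diffeomorphism $G_0:\overline\Hy^N\to B_0$. Lemma \ref{lem:main} gives admissible pairs $(\Sigma_j,G_j)$ for all $j$.

If the exhaustion ends at $j=j_0$, we take $\Sigma=\Sigma_{j_0}$. There are no critical points outside $B_{j_0}$. So $(\Int B_{j_0},M\cap\Int B_{j_0})$ is diffeomorphic to $(\R^N,M)$, preserving orientation, and all the assertions follow from admissibility.

Suppose that the exhaustion is infinite. Having constructed $G_j$, with $j\ge1$, choose a closed geodesic ball $K_j\supset K_{j-1}$, with a fixed center and radius at least $j$, such that $B_{j-1}\subset G_j(\Int K_j)$. Then choose $0<\varepsilon_j\le\varepsilon_{j-1}/2$ so small that every smooth map within $2\varepsilon_j$ of $G_j$ in $C^1(K_j)$ is an orientation preserving embedding of $K_j$ whose image contains $B_{j-1}$. We apply Lemma \ref{lem:main} so that
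\[
\|G_{j+1}-G_j\|_{C^j(K_j)}<\varepsilon_j .
\]
The maps $G_j$ converge smoothly on compact sets to a map $G$, which is within $2\varepsilon_j$ of $G_j$ in $C^1(K_j)$ for every $j$. Hence $G:\Hy^N\to\R^N$ is an orientation preserving diffeomorphism.

The submanifold $\Sigma=G^{-1}(M)$ is properly embedded and ambient isotopic to $M$. It is the smooth limit, with multiplicity one, of the submanifolds $G_j^{-1}(M)=\Sigma_j$. So it is minimal and stable. If $N=n+1$, it bounds a minimizing set by (M1).
\end{proof}

We finish with the consequences listed in the introduction.

\begin{corollary}\label{cor:abstract}
If an open $n$-manifold embeds in $\mathbb S^{N-1}$, not necessarily properly, then it embeds properly in $\Hy^N$ as a stable minimal submanifold, which is area-minimizing if $N=n+1$. In particular, {\rm(A)} and {\rm(B)} hold.
\end{corollary}

\begin{proof}
Let $e:M\to\mathbb S^{N-1}$ be an embedding. Every open manifold has a proper Morse function $\rho:M\to[1,\infty)$ without local maxima \cite{Ph}. Then $x\mapsto\rho(x)e(x)$ is a proper embedding in ribbon position, and Theorem \ref{th:main} applies.

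Taking $N=n+1$ gives (A). Every open $n$-manifold embeds in $\R^{2n-1}$ by a theorem of Hirsch \cite{Hi}, which gives (B). If $n$ is a power of $2$, the punctured projective space $\mathbb{RP}^n\setminus\{pt\}$ has $\overline w_{n-1}\ne0$. So it has no proper embedding in $\R^{2n-1}$ \cite[\S11]{MS}.
\end{proof}

Statement (D) follows from Theorem \ref{th:main}(3), applied to a ribbon disk. For the converse, take a minimal disk whose closure is $C^1$ and transverse to the ideal boundary. Large spheres about a generic point cut it in knots isotopic to its boundary, and the part inside is a ribbon disk.

Statement (C) follows from the next proposition. It is a non-compact form of a familiar phenomenon of embedded handle theory in codimension three \cite{Ro}.

\begin{proposition}
If $N\ge n+3$, every properly embedded $M\subset\R^N$ without compact components is ribbon.
\end{proposition}

\begin{proof}
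After a small isotopy, $0\notin M$, the function $\rho=|x|$ is Morse on $M$, and the radial projection $\pi:M\to\mathbb S^{N-1}$ is generic. Let $X\subset M$ be the set of singular and multiple points of $\pi$. Since $2n-(N-1)\le n-2$, it is a countable union of submanifolds of codimension at least two. We may assume that it contains no critical point of $\rho$. We will change $\rho$ but not $\pi$.

\smallskip
We first remove one local maximum $p$. Suppose that $p$ can be joined to infinity in $M\cap\{\rho>r\}$, and let $h>\rho(p)$. There is a compact embedded arc $\gamma\subset\{r<\rho<h\}\setminus X$ with these properties: $p$ is an interior point of $\gamma$, no other critical point lies on $\gamma$, $\rho$ has positive derivative along $\gamma$ at both ends, and the terminal value of $\rho$ is larger than all its other values on $\gamma$.

Use coordinates $(\tau,u)$ near $\gamma=\{u=0\}$. Choose $\lambda(\tau)\ge0$, supported in the interior of $\gamma$, such that $\partial_\tau\rho+\lambda'>0$ on $\gamma$ and $\lambda>0$ wherever $\partial_\tau\rho\le0$. Fix $\kappa>0$ such that $\partial_\tau\rho+\beta\lambda'>0$ on $\gamma$ for all numbers $\beta\in[1-\kappa,1]$. Now let $\beta:[0,\infty)\to[0,1]$ be smooth and non-increasing, equal to $1$ near $0$, and zero exactly on $[1,\infty)$. We require that $\beta''>0$ where $0<\beta\le1-\kappa$, and that $\beta+|\beta'|=o(\beta'')$ as the argument increases to $1$. Put
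\[
\rho_\delta=\rho+\lambda(\tau)\,\beta(|u|/\delta).
\]

Suppose that, for a sequence $\delta\to0$, the function $\rho_\delta$ has critical points in the tube $\{|u|<\delta\}$ with negative semidefinite Hessian. The equation $\partial_\tau\rho+\lambda'\beta=0$ shows that $\beta<1-\kappa$ at these points, and that $\lambda$ is bounded below there. The second derivative in the radial $u$-direction is $\lambda\beta''/\delta^2+O(1)$, so $\beta''=O(\delta^2)$. Hence $|u|/\delta\to1$ and $\beta+|\beta'|=o(\delta^2)$. This gives $|\nabla\rho|=o(\delta)$ at points whose distance to $p$ is at least a fixed multiple of $\delta$. That is impossible, since $p$ is non-degenerate and is the only critical point on $\gamma$.

So for small $\delta$, the Hessian has a positive eigenvalue at each critical point in the tube. A small perturbation near these points gives a Morse function $\tilde\rho\ge\rho$, with the same local maxima as $\rho$ except for $p$. On the tube, $r<\tilde\rho<h$. Since $\gamma\cap X=\emptyset$ and $M\cap\{\rho\le h\}$ is compact, the change from $\rho$ to $\tilde\rho$ is realized by a radial ambient isotopy supported in $\{r<|x|<h\}$, provided $\delta$ is small.

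\smallskip
To remove all the maxima, note that $M\cap\{\rho>r\}$ has finitely many bounded components for each regular value $r$. So we can choose $r_0<r_1<\cdots\to\infty$, with $r_1<\min\rho$, such that each point with $\rho\ge r_j$ can be joined to infinity in $\{\rho>r_{j-1}\}$. For the remaining maxima, this property persists when $\rho$ is increased elsewhere. The finitely many maxima with $r_j\le\rho<r_{j+1}$ can be removed inside the shell $\{r_{j-1}<|x|<r_{j+2}\}$. The shells with $j$ in a fixed class modulo $3$ are disjoint, so three successive ambient isotopies remove all the maxima.
\end{proof}

\begin{remark}
The bound on the codimension is sharp. If $M$ is ribbon, then $\R^N\setminus M$ is built from handles of index at most $N-2$ \cite[\S6.2]{GS}. So every loop in the complement can be freely homotoped outside any compact set.

This fails for the tube around a knotted line in $\R^3$, and for a punctured spun trefoil in $\R^4$. In both cases a component of the complement has a non-abelian knot group, while its loops outside a large ball are homotopic to powers of the meridian. A non-trivial commutator therefore cannot be pushed to infinity. By Theorem \ref{th:main}, these two surfaces are not isotopic to properly embedded minimal surfaces.
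\end{remark}

\end{document}
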